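# Hodge theory on singular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a finite directed graph whose edges are labeled by linear forms. The construction of Braden and MacPherson attaches to each vertex a sheaf on $\Gamma$, which computes intersection cohomology when $\Gamma$ comes from a variety. We consider a class of abstract graphs that contains Bruhat graphs and the face lattices of polyhedral cones. We show that freeness, the Kazhdan–Lusztig degree bound, the hard Lefschetz theorem and the Hodge–Riemann relations hold on $\Gamma$ as soon as they hold on its slices of dimension at most three. No variety, group or resolution of singularities is assumed to exist.

## 1. Introduction

Our graphs will be finite and directed. We write $e:x\to y$ for an edge, and $x\le y$ if a directed path leads from $x$ to $y$. A set of vertices is *upper* if no edge leaves it. Each edge carries a label $\alpha_e\in\mathfrak g^*$, where $\mathfrak g$ is a real vector space of finite dimension at least two. We put $S=\mathbb S(\mathfrak g^*)$, with linear forms in degree one. For a subspace $W\subset\mathfrak g^*$, the *slice* $\Gamma_W$ is obtained by keeping only the edges with $\alpha_e\in W$. Its *dimension* is $\dim W$, and slices of dimension two are called *planar*.

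Such graphs record the fixed points and invariant curves of a torus action. For acyclic regular graphs, which model manifolds, Guillemin and Zara [GZ] proved that the cohomology of $\Gamma$ has the structure predicted by Morse theory if and only if this is so for every planar slice. However, the flow-down $\{x\le w\}$ of a vertex need not be regular. It plays the role of a Schubert variety, and its natural invariant is intersection cohomology. Braden and MacPherson [BM] compute this from a sheaf on the graph. Their construction makes sense without the variety, so one can ask:

1. Do the stalks of this sheaf have the filtrations predicted by Morse theory?
2. Are they generated in degrees less than half the codimension, so that their graded ranks are Kazhdan–Lusztig polynomials?
3. Do the links satisfy hard Lefschetz and the Hodge–Riemann relations?

Outside algebraic geometry, the two basic results of this kind are Karu's theorem for non-rational polytopes [Ka] and the theorems of Elias and Williamson for Coxeter groups [EW, Wi]. The proofs use simplicial subdivisions and Bott–Samelson bimodules respectively. The decomposition theorem of Amini, Huh and Larson [AHL] likewise starts from a larger module already known to satisfy the Hodge–Riemann relations. An abstract graph comes with none of these, and Braden [Br2] pointed out the lack of an analogue of Karu's theorem for moment graphs.

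We will say that $\Gamma$ satisfies the *Hodge package* if the three questions have affirmative answers. Precise definitions, including that of a stratified one-skeleton, are in Section 2. Our main result is the following.

**Theorem.** *A stratified one-skeleton satisfies the Hodge package if the first question has an affirmative answer on its slices of dimension at most three, and the other two have affirmative answers on its planar slices.*

Thus positivity has to be checked only in the plane. The condition in dimension three is linear-algebraic.

**Example 1. Morse–Smale graphs.** Suppose the labels at each vertex are pairwise independent, and all labels are positive on some $\xi\in\mathfrak g$. Suppose there is a moment map $\mu$, with $\mu_y-\mu_x\in\mathbb R_{>0}\alpha_e$ for every $e:x\to y$. Let $\Delta_y$ be the set of weights $-\alpha_e$ of the edges ending at $y$. We call $\Gamma$ *Morse–Smale* if, for every $e:x\to y$,
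$$\Delta_y\setminus\{-\alpha_e\}\equiv\Delta_x\sqcup B_e\pmod{\alpha_e}\tag{1.1}$$
for some multiset $B_e$. This is the graph analogue of Whitney's condition on a cell decomposition, and Bruhat graphs satisfy it. The planar hypothesis of the theorem holds whenever the flow-downs in the planar slices are one-skeleta satisfying the Morse package of [GZ].

**Example 2. Polyhedral cones.** Let $\Gamma$ be the Hasse diagram of the faces of a pointed polyhedral cone in a Euclidean space. Label $x\to y$ by the inward unit normal of the facet $x$ in $y$. The idea of treating face lattices and Bruhat intervals in parallel is due to Dyer [Dy2]. Here the hypotheses are elementary statements about convex polygons, and the conclusion is Karu's theorem. The cone over a pentagram shows that "three" cannot be replaced by "two".

The paper is arranged as follows. Section 3 treats the first question by a depth argument. The result is the analogue, for links, of the theorem of [GZ]. Section 4 equips links with a duality and sets up an induction. Sections 5 and 6 prove a weak Lefschetz theorem, and Section 7 closes the induction. Section 8 derives the consequences and checks the examples. Two lemmas of linear algebra are in the Appendix.

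Several ingredients come from earlier work. Factoring the Lefschetz operator through a Rouquier complex is the method of [EW, Wi], and related complexes are constructed for matroids in [BHMPW]. Section 5 is modeled on hyperbolic localization [Br1], and Lemma A.1 on the Laplacian argument of [GN].

The new step is the proof of weak Lefschetz. The Hodge–Riemann relations for smaller intervals show that the relevant complex is exact below the middle degree, except possibly at its first two terms. As in the acyclicity lemma of [PS], a failure at those two terms would be visible in codimension two, and hence on a planar slice.

## 2. The Main Result

**Definition 2.1.** A *stratified one-skeleton* is a labeled graph together with an integer $\sigma_x$ for each vertex and, for each edge $e:x\to y$, a multiset $B_e$ of $\sigma_y-\sigma_x-1$ nonzero elements of $\mathfrak g^*/\mathbb R\alpha_e$. These are subject to three axioms.

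**Axiom A1.** The labels of the edges at a vertex, incoming and outgoing, are pairwise linearly independent.

**Axiom A2.** For each plane $W\subset\mathfrak g^*$ there are finite multisets $N_y\subset\mathfrak g^*\setminus W$ such that, for every edge $e:x\to y$ of $\Gamma_W$,
$$N_y\equiv N_x\sqcup\{\beta\in B_e:\beta\notin W/\mathbb R\alpha_e\}\pmod{\alpha_e}.$$

**Axiom A3.** There are given $\xi_x\in\mathfrak g$, positive on the labels of the edges leaving $x$, and $\lambda^w_x\in\mathfrak g^*$ for $x\le w$, such that
$$\lambda^w_w=0,\qquad \lambda^w_x\equiv\lambda^w_y \pmod{\alpha_e}\ \text{ for } e:x\to y\le w,\qquad \lambda^w_x(\xi_x)>0\ \text{ for } x<w.$$

A Morse–Smale graph satisfies these axioms with $\sigma_y=|\Delta_y|$, $N_y=\Delta_y\setminus W$, $\xi_x=\xi$ and $\lambda_x^w=\mu_w-\mu_x$.

In a slice $\Gamma_W$ we replace $\mathfrak g^*$ by $W$ and keep the elements of $B_e$ that lie in $W/\mathbb R\alpha_e$. A planar slice is again a stratified one-skeleton, with $\sigma_y$ replaced by $\sigma_y-|N_y|$.

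A *sheaf* $\mathcal F$ consists of finitely generated graded free $S$-modules $\mathcal F_x$ and homogeneous $S$-linear maps $r_e:\mathcal F_x\to\mathcal F_y/\alpha_e\mathcal F_y$ of degree zero. A *section* is a family $(a_x)$ with $r_ea_x\equiv a_y$.

The *saturation* $\hat A$ of a submodule $A\subset\Sigma$ consists of the elements of $\Sigma$ that lie in $A_{\mathfrak p}$ for every prime $\mathfrak p$ of height at most two. The Auslander–Buchsbaum formula, applied to $\Sigma/A$, gives:
$$\text{if $A$ and $\Sigma$ have projective dimension at most one, then }\hat A=A.\tag{2.1}$$

Let $\partial\mathcal F_x$ be the saturation, in $\bigoplus_{e:x\to y}\mathcal F_y/\alpha_e\mathcal F_y$, of the image of the sections over $\{y>x\}$. Call $\mathcal F$ *flabby* if the image of $\mathcal F_x$ is $\partial\mathcal F_x$ for every $x$.

**Definition 2.2.** The *intersection sheaf* $\mathcal I=\mathcal I^w$ has stalk $S$ at $w$ and stalk zero at every $x\not\le w$. For $x<w$, the stalk $\mathcal I_x$ is the minimal graded free cover of $\partial\mathcal I_x$.

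This is the construction of [BM] with a saturation inserted. By (2.1), the two agree whenever the kernels of the covers in [BM] are free, which is the Verma flag property of [Fi].

For $\eta\in\mathfrak g$ put
$$\mathcal F_x^\eta=\{a\in\mathcal F_x: r_ea=0\text{ whenever }\alpha_e(\eta)<0\},\qquad \mathcal F_x^!=\mathcal F_x^{-\xi_x}.$$
Call $\eta\in\ker\alpha_e$ *admissible* for $e:x\to y$ if it annihilates no element of $B_e$ and no label of another edge leaving $x$ or $y$. Let $\epsilon_e^\eta$ be the product of the $\beta\in B_e$ with $\beta(\eta)<0$. By A1, $\mathcal F_y/\mathcal F_y^\eta$ has no $\alpha_e$-torsion, so $\mathcal F_y^\eta/\alpha_e\mathcal F_y^\eta$ is a submodule of $\mathcal F_y/\alpha_e\mathcal F_y$.

**Definition 2.3.** $\Gamma$ satisfies the *Hodge package* if every $\mathcal I=\mathcal I^w$ has the following three properties, in which $d=\sigma_w-\sigma_x$.

**H1.** For every $e:x\to y$ and every admissible $\eta$,
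$$r_e(\mathcal I_x^\eta)=\epsilon_e^\eta\cdot(\mathcal I_y^\eta/\alpha_e\mathcal I_y^\eta).$$

**H2.** For $x<w$, the module $\mathcal I_x$ is generated in degrees less than $d/2$.

**H3.** There are symmetric $S$-bilinear forms $Q_x$ on $\mathcal I_x$, of degree $-d$, with values in $(\prod_{e:x\to y}\alpha_e)^{-1}S$, such that $Q_w(1,1)=1$ and
$$\bigl(\alpha_eQ_x(a,b)\bigr)\big|_{\ker\alpha_e}=\frac{Q_y(r_ea,r_eb)}{\prod_{\beta\in B_e}\beta}.\tag{2.2}$$
They are *positive* in the following sense. If $a$ has degree $k$, has nonzero value at $\xi_x$, and satisfies $Q_x(a,b)(\xi_x)=0$ for all $b$ of degree less than $k$, then $(-1)^kQ_x(a,a)(\xi_x)>0$.

By Lemma 4.3, H2 and positivity together amount to hard Lefschetz and the Hodge–Riemann relations for the link of $x$.

**Theorem 2.1.** *Let $\Gamma$ be a stratified one-skeleton. Suppose that*

*(i) every slice of dimension at most three satisfies H1, and*

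*(ii) every planar slice satisfies H2 and H3.*

*Then $\Gamma$ satisfies the Hodge package.*

Condition (i) is necessary, by Lemma 3.1. We do not prove a converse for (ii).

The theorem has a purely numerical consequence. Suppose all the $\xi_x$ equal $\xi$, and fix a generic $\zeta\in\mathfrak g$. Define $t_e$ by $\alpha_e(\zeta+t_e\xi)=0$, and let $m_e$ be the number of elements of $B_e$ that are negative at $\zeta+t_e\xi$. Following Dyer's formula for Coxeter groups [Dy1], put
$$R_{x,z}(q)=\sum\ \prod_i\,(q-1)q^{m_{e_i}},$$
where the sum is over the paths $e_1,e_2,\dots$ from $x$ to $z$ with $t_{e_1}<t_{e_2}<\cdots$.

**Theorem 2.2.** *Under the hypotheses of Theorem 2.1, there are unique polynomials $P_{x,w}$ with $P_{w,w}=1$, with $\deg P_{x,w}<d/2$ for $x<w$, and with*
$$q^dP_{x,w}(q^{-1})=\sum_{x\le z\le w}R_{x,z}(q)P_{z,w}(q).$$
*Their coefficients are nonnegative. So are those of $(-1)^d(P^{-1})_{x,w}$.*

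There is also a global statement. An intersection sheaf on a Morse–Smale graph *has generating classes* if the following holds for generic $\eta$ and every $y$. The values at $y$ of the global sections that vanish at all $z$ with $\mu_z(\eta)<\mu_y(\eta)$ make up the module
$$\Bigl(\prod_{\beta\in\Delta_y,\ \beta(\eta)<0}\beta\Bigr)\,\mathcal I_y^\eta .$$

**Theorem 2.3.** *Let $\Gamma$ be a Morse–Smale graph, with $\mu$ injective, satisfying (i) and (ii). Suppose the intersection sheaves of its planar slices have generating classes. Then the global sections of $\mathcal I^w$, modulo $\mathfrak g^*$, satisfy Poincaré duality in degree $\sigma_w$, and satisfy hard Lefschetz and the Hodge–Riemann relations for multiplication by $-\mu$.*

## 3. The Morse filtration

If $\mathcal F$ is flabby on an upper set $U$, then sections over a smaller upper set extend to $U$, one vertex at a time. So $\partial\mathcal F_x$ can be computed from the sections over any such $U$ that contains $\{y>x\}$ but not $x$. We also use the word flabby for sheaves on a slice with coefficients in $S$ or in a localization of $S$.

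**Lemma 3.1.** *Let $\mathcal F$ be flabby, let $\mathfrak p\subset S$ be prime, and put $W=\mathfrak p\cap\mathfrak g^*$. Then $\mathcal F_{\mathfrak p}$ is a direct sum of intersection sheaves of $\Gamma_W$, tensored with $S_{\mathfrak p}$.*

*Proof.* After localization, the edges outside $\Gamma_W$ impose no conditions. Sections and saturation commute with localization and with the extension $\mathbb S(W)\subset S$. Hence, by descending induction, all the sheaves in question are flabby on $\Gamma_W$.

Suppose the decomposition has been found above $x$. The stalks at $x$ of its summands form a minimal free cover of $(\partial\mathcal F_x)_{\mathfrak p}$, because $W\subset\mathfrak p$. Over a local ring, any other free cover is the sum of this one and a free module mapping to zero. That free module supplies copies of the intersection sheaf of $x$. ∎

**Lemma 3.2.** *Let $\mathcal F^\bullet,\mathcal G^\bullet$ be bounded complexes of flabby sheaves on an upper set $U$, and let $U'\subset U$ be upper. If $\mathcal F_y^\bullet$ is exact for all $y\in U\setminus U'$, then restriction*
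$$\operatorname{Hom}_U^\bullet(\mathcal F,\mathcal G)\to\operatorname{Hom}_{U'}^\bullet(\mathcal F,\mathcal G)$$
*is a quasi-isomorphism.*

*Proof.* Add one vertex $y$ at a time. A morphism defined above $y$ maps $\partial\mathcal F_y$ to $\partial\mathcal G_y$, and so lifts to the free module $\mathcal F_y$. Thus restriction is onto. Its kernel is $\operatorname{Hom}^\bullet(\mathcal F_y,\mathcal G_y^!)$, which is exact because $\mathcal F_y^\bullet$ is contractible. ∎

Fix $x$ and a generic $\zeta$. The label of an edge $e_j:x\to y_j$ vanishes at exactly one point $\eta_j=\zeta+t_j\xi_x$, and this point is admissible. Number the edges so that $t_1>\dots>t_m$, and put
$$F_j=\{a\in\mathcal I_x:r_{e_1}a=\dots=r_{e_j}a=0\},\qquad T_j=\epsilon_{e_j}^{\eta_j}\cdot\bigl(\mathcal I_{y_j}^{\eta_j}/\alpha_{e_j}\mathcal I_{y_j}^{\eta_j}\bigr).$$
Then $F_{j-1}=\mathcal I_x^{\eta_j}$. Since H1 depends only on signs, it is equivalent to the assertion that, for generic $\zeta$, the map $r_{e_j}$ induces an isomorphism
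$$F_{j-1}/F_j\simeq T_j.\tag{3.1}$$

**Proposition 3.3.** *If (i) holds, then $\Gamma$ satisfies H1, and all the modules $\mathcal I_x^\eta$ are free.*

*Proof.* We use descending induction on $x$. Each $T_j$ is then free over $S/\alpha_{e_j}$. Let $A_j$ be the image of $\mathcal I_x$ in $\Sigma_j=\bigoplus_{i\le j}\mathcal I_{y_i}/\alpha_{e_i}\mathcal I_{y_i}$.

By Lemma 3.1 and (i), the isomorphism (3.1) holds at every prime of height at most three. At such a prime each $A_j$ is filtered by the $T_i$, so it is saturated by (2.1). Since $T_j$ is also saturated, there is an exact sequence
$$0\to T_j\to\hat A_j\to\hat A_{j-1}\to Z\to0$$
in which $Z$ is supported in codimension at least four.

Suppose $Z\neq0$, and localize at a minimal prime $\mathfrak p$ of its support. Let $J$ be the image of $\hat A_j$. Since $H^0_{\mathfrak p}(\hat A_{j-1})=0$, the module $Z$ embeds in the local cohomology $H^1_{\mathfrak p}(J)$. The modules $T_j$ and $\Sigma_j$ have depth at least three, so
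$$H^2_{\mathfrak p}(T_j)=0,\qquad H^1_{\mathfrak p}(\hat A_j)=H^0_{\mathfrak p}(\Sigma_j/\hat A_j)=0,$$
the last equality by saturation. Hence $H^1_{\mathfrak p}(J)=0$, a contradiction.

Thus every $\hat A_j$ is a quotient of $\hat A_m=\partial\mathcal I_x=A_m$. So $\hat A_j=A_j$, which proves (3.1). It follows that $A_j$ has projective dimension at most one, and so $F_j$ is free. Finally, $\mathcal I_x^\eta$ is one of the $F_j$ if we take $\zeta$ close to $\eta+t\xi_x$ with $t>0$ small. ∎

Writing $\operatorname{rk}$ for graded rank, a polynomial in $q$, we obtain
$$\operatorname{rk}F_j=\operatorname{rk}F_{j-1}+(q-1)\operatorname{rk}T_j.\tag{3.2}$$
We write $\chi$ for the value of $\operatorname{rk}$ at $q=-1$.

## 4. Links

From now on we assume (i) and (ii). We prove the following statements by induction on $d$, for all $w$ and all $x\le w$ with $\sigma_w-\sigma_x=d$.

**(a)** H2 and H3 hold for $\mathcal I^w$ at $x$.

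**(b)** If $\eta$ annihilates no label of an edge leaving $x$, then $Q_x$ is a perfect pairing $\mathcal I_x^\eta\times\mathcal I_x^{-\eta}\to S$, and the real form $Q_x(\eta)$ has signature $\chi(\mathcal I_x^\eta)$.

**(c)** The vertex $w$ has a resolution over $\{y:\sigma_y\ge\sigma_w-d\}$.

Here a *resolution* of $w$ over an upper set $U$ is a bounded complex of sheaves on $U$, with differential $D$ of degree zero, of the form
$$C^0=\mathcal I^w,\qquad C^i=\bigoplus_{z\in U,\ z<w}\mathcal I^z\otimes M_z^i\quad(i\ge1).$$
The vector space $M_z^i$ is concentrated in degree $k=(\sigma_w-\sigma_z-i)/2$, is zero unless $k$ is an integer, and carries a definite form of sign $(-1)^k$. We require that $C_y$ be exact for $y\ne w$, and that
$$DD^*+D^*D=\lambda_y^w\quad\text{on }C_y.\tag{4.1}$$
The adjoint $D^*$ exists by (b), because $D$ preserves the dual lattices $C_y^!$. It has degree one. Taking residues in (2.2) shows that it is a morphism of sheaves.

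The case $d=0$ is trivial. We run the induction first for the planar slices, where (a) is a hypothesis, and then for $\Gamma$. Until the end of Section 7 we fix $x<w$, assume the statements for smaller $d$, and put $n=d-1$.

**Lemma 4.1.** *There is a symmetric form $Q_x$ of degree $-d$, with values in $(\prod_j\alpha_{e_j})^{-1}S$, satisfying (2.2).*

*Proof.* For planar graphs this is assumed. In general, let $a,b$ belong to a homogeneous basis of $\mathcal I_x$, and put $f=\prod_j\alpha_{e_j}$. Equation (2.2) prescribes $fQ_x(a,b)$ as an element of the total quotient ring of $S/f$, and we must show that this element lies in $S/f$. This ring is Cohen–Macaulay, so it suffices to check at primes $\mathfrak p\subset S$ of height at most two. The only case that needs an argument is that in which $W=\mathfrak p\cap\mathfrak g^*$ is a plane.

Over $S_{\mathfrak p}$ saturation has no effect, so $a$ and $b$ extend to sections above $x$ in $\Gamma_W$. By A2, the functions
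$$g_y=Q_y(a_y,b_y)\Big/\prod_{\beta\in N_y}\beta$$
satisfy the residue relations (2.2) of $\Gamma_W$.

For each $z$, extend the generator of the intersection sheaf of $z$ on $\Gamma_W$ to a section $s$. Put $m_{y,z}=Q_y(s_y,s_y)$, using the planar forms. These functions satisfy the same relations, they are defined at $y=x$ as well, and $m_{z,z}=1$.

If $z$ is maximal with $g_z\ne0$, then $g_z$ has no residues, so $g_z\in S_{\mathfrak p}$. Subtracting $g_zm_{\cdot,z}$ and repeating, we find that $g_y=\sum_zc_zm_{y,z}$ above $x$, with $c_z\in S_{\mathfrak p}$. Then $(\prod_{\beta\in N_x}\beta)\sum_zc_zm_{x,z}$ has the prescribed residues at $\mathfrak p$. ∎

Put $u=\lambda_x^w$, and scale $\xi=\xi_x$ so that $u(\xi)=1$. Then $S=S'[u]$, where $S'=\mathbb S(\xi^\perp)$. By (3.1), $\partial\mathcal I_x$ is a free $S'$-module. Let $\langle a,b\rangle\in S'$ be the sum of the residues of $Q_x(a,b)$ in the variable $u$. By (2.2) this is a form on $\partial\mathcal I_x$, of degree $-n$. The *link* of $x$ is
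$$L=\partial\mathcal I_x\otimes_{S'}\mathbb R.$$

**Lemma 4.2.** *The form $\langle\,,\rangle$ on $\partial\mathcal I_x$ is perfect, and the induced form on $L$ has signature $\sum_k(-1)^k\dim L_k$.*

*Proof.* Compare the filtrations (3.1) for $\zeta$ and $-\zeta$. In the second the edges come in the reverse order, and $\eta_j$ is replaced by $-\eta_j$. So the pairing between the two filtrations is block triangular. Since $\epsilon_e^\eta\epsilon_e^{-\eta}=\prod_{\beta\in B_e}\beta$, the $j$-th diagonal block is a positive multiple of the pairing of $\mathcal I_{y_j}^{\eta_j}$ with $\mathcal I_{y_j}^{-\eta_j}$, reduced modulo $\alpha_{e_j}$. This is perfect by (b).

It follows that the signature is the same at all points of $\mathfrak g/\mathbb R\xi$. At $\zeta$ the form is an orthogonal sum over the edges. By (b), the $j$-th summand has signature
$$(-1)^{\deg\epsilon_{e_j}^{\eta_j}}\chi(\mathcal I_{y_j}^{\eta_j})=\chi(T_j).$$
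These numbers add up to $\sum_k(-1)^k\dim L_k$. ∎

The term *Lefschetz module* is defined in the Appendix.

**Lemma 4.3.** *Statement (a) holds if and only if $L$ is a Lefschetz module of degree $n$. In that case (b) holds too.*

*Proof.* The free $\mathbb R[u]$-module $I=\mathcal I_x\otimes_{S'}\mathbb R$ is a minimal cover of $L$. For $a,b\in I$ of degrees $i,j$ with $i+j\le n$, we have
$$Q_x(a,b)(\xi)=\langle u^{n-i-j}a,b\rangle.$$
By Gram–Schmidt, (a) says that $I$ has a homogeneous basis $a_i$, of degrees $k_i\le n/2$, with $Q_x(a_i,a_j)(\xi)=(-1)^{k_i}\delta_{ij}$. If $L$ is a Lefschetz module, we get such a basis by lifting an orthogonal basis of its primitive part. Conversely, suppose such a basis is given. Since $L$ is the quotient of $I$ by the radical of $\langle\,,\rangle$, it is the Lefschetz module $\bigoplus_i a_i\mathbb R[u]/(u^{d-2k_i})$.

Now assume (a), and let $\rho_j$ be the rank of $\mathcal I_{y_j}$. The pairing in (b) has no poles. By (3.1), its determinant is a nonzero constant times $\det Q_x\cdot\prod_j\alpha_{e_j}^{\rho_j}$. This polynomial is nonzero at $\xi$ and has degree $\sum_i(2k_i-d)+\dim L=0$. So the pairing is perfect.

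The signature formula holds at $\xi$, and hence throughout the chamber of $\xi$. As $t$ decreases through $t_j$, the form $Q_x(\zeta+t\xi)$ passes through a simple pole. The residue has rank $\rho_j$ and signature $\chi(T_j)$. The determinant has a pole of order exactly $\rho_j$, so the regular part is nondegenerate on the kernel of the residue. The signature therefore drops by $2\chi(T_j)$, in agreement with (3.2). ∎

## 5. The localization theorem

Let $W$ be a plane. Let $\eta\in\mathfrak g$ annihilate $W$, but no label outside $W$ and no element of any $N_y$. Let $\nu_y$ be the product of the $\beta\in N_y$ with $\beta(\eta)<0$.

**Theorem 5.1.** *If $\mathcal F$ is a direct sum of shifted intersection sheaves, then the modules $\mathcal G_y=\nu_y\mathcal F_y^\eta$ form a flabby sheaf of $S$-modules on $\Gamma_W$. It coincides with $\mathcal F$ after localization at the prime $(W)$.*

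*Proof.* The last assertion is clear, and the $\mathcal G_y$ are free by Proposition 3.3.

Let $e:y\to z$ be an edge of $\Gamma_W$, and let $\mathfrak q\ne(W)$ be a prime of height at most two that contains $\alpha_e$. All elements of $W\setminus\mathbb R\alpha_e$ are units at $\mathfrak q$. Choose an admissible $\eta'\in\ker\alpha_e$ close to $\eta$. At $\mathfrak q$ we have $\mathcal F_y^{\eta'}=\mathcal F_y^\eta$ and $\mathcal F_z^{\eta'}=\mathcal F_z^\eta$. By A2, $\nu_y\epsilon_e^{\eta'}$ is a unit times $\nu_z$ modulo $\alpha_e$. So H1 gives
$$r_e(\mathcal G_y)_{\mathfrak q}=(\mathcal G_z/\alpha_e\mathcal G_z)_{\mathfrak q}.\tag{5.1}$$
The inclusion $\subset$ also holds at $(W)$. By (2.1) it holds globally, so $\mathcal G$ is a sheaf.

The image of $\mathcal G_y$ in $\bigoplus\mathcal G_z/\alpha_e\mathcal G_z$ is isomorphic, up to a shift, to $\mathcal F_y^{\eta+t\xi_y}/\mathcal F_y^{\eta-t\xi_y}$ for small $t>0$. It has projective dimension at most one, so it is saturated. It agrees with $\partial\mathcal G_y$ at $(W)$ by Lemma 3.1, and at the other primes of height at most two by (5.1) and A1. Hence it equals $\partial\mathcal G_y$. ∎

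## 6. The weak Lefschetz theorem

Let $C$ be the resolution of $w$ over $\{y:\sigma_y>\sigma_x\}$, and put
$$K^i=\partial C^i_x,\qquad L^i=K^i\otimes_{S'}\mathbb R.$$
Then $L^0=L$. For $i\ge1$, the induction hypothesis and Lemma 4.3 show that $L^i$ is a Lefschetz module of degree $n-i$. The maps $D$ and $D^*$ are adjoint on $L^\bullet$. Since $u\equiv\lambda_y^w$ modulo the label of $x\to y$, they satisfy $DD^*+D^*D=u$.

We say that an element of degree $k$ in the $i$-th term of a complex has *weight* $i+2k$. Let $K^\eta\subset K$ consist of the elements whose components vanish on the edges with $\alpha_e(\eta)<0$.

**Lemma 6.1.** *If $x<y<w$ and $\lambda_y^w(\eta)\ge0$, then $C_y^\eta$ is exact. If $u(\eta)\ge0$, then $K/K^\eta$ is exact.*

*Proof.* Add to $\eta$ a small positive multiple of $\xi_y$, and then a smaller generic vector. This does not change $C_y^\eta$, so we may assume that $\eta$ is generic and $\lambda_y^w(\eta)>0$.

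By (3.1), $C_y/C_y^\eta$ is filtered by shifts of the complexes $C_z^{\eta'}/\alpha_eC_z^{\eta'}$. Here $e:y\to z\le w$, and $\eta'=\eta+t\xi_y\in\ker\alpha_e$ with $t>0$. We have $\lambda_z^w(\eta')=\lambda_y^w(\eta')>0$, so $z\ne w$. By descending induction $C_z^{\eta'}$ is exact, and hence contractible. As $C_y$ is exact, so is $C_y^\eta$. The same filtration applies to $K/K^\eta$. ∎

**Theorem 6.2.** *The complexes $L^\bullet$ and $K^\bullet$ are exact in weights less than $n$.*

*Proof.* As a complex of graded free $S'$-modules, $K$ is the sum of a contractible complex and a minimal one. The generators of the minimal complex correspond to a basis of the cohomology of $L^\bullet$. So it suffices to treat $L^\bullet$.

If the graph is planar, then $L^0$ is a Lefschetz module by hypothesis, and Lemma A.1 gives the result. Let $\dim\mathfrak g\ge3$. Let $c$ be a generator of least weight of the minimal complex, and suppose that this weight is less than $n$. By minimality, $Dc$ involves only generators of smaller weight. So $c$ is a cocycle, and it defines a nonzero class in some $H^i(K)$. Lemma A.1 applies at every $i\ge2$, so $i\le1$.

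*The case $i=0$.* Since $C_y$ is contractible for $y\ne w$, the module $H^0(K)$ consists of the elements of $K^0$ supported on an edge $x\to w$. By A1 and A3 there is at most one such edge. If there is none, then $H^0(K)=0$.

If there is one, taking the component on it defines a surjection $K^0\to S'$. By Lemma 4.2 this map is $\langle\theta,\cdot\,\rangle$ for some $\theta$ of degree $n$. The element $\theta$ is supported on that edge and generates a direct summand of $K^0$. Hence $H^0(K)=S'\theta$, which lies in weights at least $2n$.

In either case $i\neq0$, and $K^0/H^0(K)$ is free.

*The case $i=1$.* By the last remark, $K^1/DK^0$ has projective dimension at most one over $S'$. Its associated primes therefore have height at most one. Consequently $c$ is nonzero in $H^1(K)_{\mathfrak p}$ for some prime $\mathfrak p\subset S$ of height at most two. Put $W=\mathfrak p\cap\mathfrak g^*$.

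If $\dim W\le1$, then $K_{\mathfrak p}$ is zero or a localization of a single $C_y/\alpha_eC_y$, and it has no $H^1$. So $W$ is a plane and $\mathfrak p=(W)$. Let $U$ be the set of vertices strictly above $x$ in $\Gamma_W$. If $w\notin U$, then $C_{\mathfrak p}$ is contractible on $U$ by Lemma 3.2, and $K_{\mathfrak p}$ is exact. So $w\in U$, and therefore $u\in W$.

Let $d_W=d-|N_w|+|N_x|$ be the value of $d$ in the slice, and choose $\eta$ as in Section 5. The values of $\deg\nu_w-\deg\nu_x$ for $\eta$ and for $-\eta$ add up to $d-d_W$. We choose the sign so that
$$2(\deg\nu_w-\deg\nu_x)\ge d-d_W.\tag{6.1}$$

Apply Theorem 5.1 to the terms of $C$, to obtain a complex $\mathcal G$ on $U$. Since $u(\eta)=0$, Lemma 6.1 shows that $c$ is represented in $K^\eta$. Project to the edges of $\Gamma_W$ and multiply by $\nu_x$. This gives a map $K^\eta\to\partial\mathcal G_x$ of degree $\deg\nu_x$, which is an isomorphism at $\mathfrak p$. So the image of $c$ in $H^1(\partial\mathcal G_x)$ is nonzero.

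For $y\in U$ with $y<w$ we have $\lambda_y^w(\eta)=u(\eta)=0$, so $\mathcal G_y$ is exact by Lemma 6.1. At $w$ the complex is $\nu_wS$, and at vertices not below $w$ it is zero. By Lemma 3.2, $\mathcal G$ is homotopy equivalent on $U$ to the resolution of $w$ in $\Gamma_W$, tensored with $S$ and shifted by $\deg\nu_w$. The planar case of the theorem now gives
$$1+2(\deg c+\deg\nu_x-\deg\nu_w)\ge d_W-1.$$
By (6.1), the weight of $c$ is at least $d-1=n$. This is a contradiction. ∎

**Corollary 6.3.** *$L$ is a Lefschetz module. Hence (a) and (b) hold.*

*Proof.* By Theorem 6.2 and Lemma A.2, the Hodge–Riemann relations hold in degrees less than $n/2$. This suffices if $n$ is odd. If $n$ is even, the signature of $L$ is the sum of the signatures of its primitive parts $\Pi_k$. By Lemma 4.2 it equals
$$\sum_k(-1)^k\dim L_k=\sum_{k\le n/2}(-1)^k\dim\Pi_k.$$
So the form on $\Pi_{n/2}$ is definite, of sign $(-1)^{n/2}$. ∎

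## 7. Passing a vertex

It remains to extend the resolution to $x$. Vertices with the same value of $\sigma$ are not adjacent, so they can be treated separately.

Let $E^i$ be the stalk at $x$ of the sum of intersection sheaves that defines $C^i$. By (a) and (b), $E^i$ is generated in weights at most $d-1$, and $(E^i)^!$ lies in weights at least $d+1$. Lift the differential of $K$ to maps $\delta:E^i\to E^{i+1}$. Then $\delta^2$ takes values in $E^!$, so it vanishes in weights at most $d-2$.

**The differential.** The complex $\bar E=E/\mathfrak g^*E=L^\bullet/uL^\bullet$ is exact in weights at most $d-2$. Indeed, suppose $a\in L^i$ has such a weight and $Da=ub$. Then $uDb=0$, so $Db=0$ by hard Lefschetz. By Theorem 6.2 we have $b=Dc$, and the cocycle $a-uc$ is a coboundary.

Let $M^{i+1}$ be the part of $\bar E^i/\delta\bar E^{i-1}$ of weight $d-1$. It lies in degree $(d-1-i)/2$. Let $\pi:E^i\to S\otimes M^{i+1}$ be the $S$-linear map of degree zero that induces the projection. Its kernel is generated by the elements of weight at most $d-2$ and by the images under $\delta$ of the elements of weight $d-2$. Hence $\delta^2=-\iota\pi$ for a map $\iota:S\otimes M^{i+1}\to(E^{i+2})^!$.

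We also have $\pi\delta=0$. On generators of weight at most $d-2$ this follows from the definition. On generators of weight $d-1$ it holds because the target is zero, by parity. Put
$$C_x^i=E^i\oplus(S\otimes M^i),\qquad D=\delta+\pi\ \text{ on }E,\qquad D=\iota\ \text{ on }S\otimes M.$$
This adds the summand $\mathcal I^x\otimes M^i$ to $C^i$. The map $D$ is a morphism of sheaves, because $\iota$ takes values in $E^!$. We have $D^2=0$ on $E$, and hence on $C_x=E+DE$. By construction $C_x$ is exact modulo $\mathfrak g^*$, so it is contractible.

**The forms.** We have $M^0=0$. Suppose that definite forms have been chosen on $M^0,\dots,M^i$, and that (4.1) holds on $C_x^j$ for $j<i$. Let $D'$ be the component of $D:C_x^i\to C_x^{i+1}$ in $E^{i+1}$. Define a form on $C_x^i$ by
$$\Psi(a,b)=Q(ua,b)-Q(D^*a,D^*b)-Q(D'a,D'b).$$
By (4.1) above $x$, it has no residues, so it takes values in $S$. Its value on $a,b$ has degree equal to their average weight minus $(d-1)$.

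The form $\Psi$ vanishes when $a\in DC_x^{i-1}$, since $DD^*D=uD$ on $C_x^{i-1}$. The free module $C_x^i/DC_x^{i-1}$ is generated in weights at most $d-1$, and its generators of weight $d-1$ make up $M^{i+1}$. So $\Psi$ is the pull-back of a real symmetric form on $M^{i+1}$. We give $M^{i+1}$ this form. Provided it is nondegenerate, (4.1) then holds on $C_x^i$.

**The sign.** Suppose $M^{i+1}\ne0$, and put $k=(d-1-i)/2$. By parity $M^i=0$. Evaluate everything at $\xi$, where $u=1$, and filter each fiber by the spans $V_j$ of the generators of degree at most $j$. The fiber of $E^i$ is $V_k$, and
$$M^{i+1}=V_k/(V_{k-1}+\operatorname{im}D).$$
By (a), $Q$ is nondegenerate on $V_{k-1}$ and is definite of sign $(-1)^k$ on its orthogonal complement. So a nonzero class in $M^{i+1}$ has a representative $a$ orthogonal to $V_{k-1}+\operatorname{im}D$. For this representative, $D^*a=0$ and $(-1)^kQ(a,a)>0$.

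The fiber of $E^{i+1}$ equals its step $V_{k-1}$. The element $D'a$ is orthogonal to its step $V_{k-2}$, because the adjoint of $D'$ has degree one. So $(-1)^{k-1}Q(D'a,D'a)\ge0$, and therefore $(-1)^k\Psi(a,a)>0$.

This proves (c), and completes the proof of Theorem 2.1. ∎

## 8. Counting paths and taking cones

*Proof of Theorem 2.2.* Put $P_{x,w}=\operatorname{rk}\mathcal I_x^w$. The degree bound is H2. By (b), $\operatorname{rk}\mathcal I_x^!=q^dP_{x,w}(q^{-1})$. By (3.2),
$$\operatorname{rk}\mathcal I_x^{\zeta+t\xi}=P_{x,w}+\sum_{e:x\to y,\ t_e>t}(q-1)q^{m_e}\operatorname{rk}\mathcal I_y^{\zeta+t_e\xi}.$$
Iterating this and letting $t\to-\infty$ gives the recursion. The degree bound makes its solution unique. Finally, the resolution of $w$ is exact away from $w$, so
$$(P^{-1})_{x,w}=(-1)^d\sum_k q^k\dim M_x^{d-2k}\qquad(x<w).\qquad∎$$

*Proof of Theorem 2.3.* Adjoin a variable $h$ to $\mathfrak g^*$. Adjoin to $\Gamma$ a vertex $o$, with an edge $o\to y$ labeled $\mu_y+h$ for every $y$. The new graph satisfies A1 and (1.1), with $B_{o\to y}=\Delta_y$. It satisfies A3 with $\lambda_o^w=\mu_w+h$, where $\xi_o$ vanishes on $\mathfrak g^*$ and $h(\xi_o)=1$.

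The module $\partial\mathcal I_o^w$ is the module of global sections of $\mathcal I^w$ on $\Gamma$, with $h$ acting as $-\mu$. This module is already saturated, since it is cut out by congruences modulo primes of height two. So it suffices to check (i) and (ii) at $o$, and then to apply Lemma 4.3.

In a slice of dimension at most two, an interval starting at $o$ is an edge or a triangle $o\to y\to z$. For a triangle, write $\mu_z-\mu_y=c\,\alpha_{y\to z}$ with $c>0$. Then
$$\mathcal I_o^z\ \text{has rank one},\qquad Q_o(1,1)=\frac{c}{(\mu_y+h)(\mu_z+h)},$$
and H1–H3 are immediate. In a slice of dimension three, H1 at the edges leaving $o$ says precisely that the intersection sheaves of a planar slice of $\Gamma$ have generating classes. ∎

**Example 1, continued.** Suppose a flow-down in a planar slice is a one-skeleton in the sense of [GZ] and admits a generating family. The dimension criterion [GZ, Theorem 2.1] does not involve the direction, and $\mu$ makes every generic direction acyclic. So there is a generating family for every generic direction. The one for $-\xi$ shows that the sheaf with all stalks $\mathbb S(W)$ on the flow-down is flabby. Hence it is the intersection sheaf, and it has generating classes.

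Let $U_x$ be the set of labels of the edges of the flow-down that leave $x$. Axiom A3 of [GZ], together with (1.1), gives
$$U_x\setminus\{\alpha_e\}\equiv U_y\sqcup B_e\pmod{\alpha_e}.$$
So H1–H3 hold, with $Q_x(1,1)=1/\prod_{\alpha\in U_x}\alpha$.

**Example 2, continued.** Take $\sigma_x=\dim x$, and let all $B_e$ and $N_y$ be empty. Let $\xi_x$ be a supporting functional that cuts out the face $x$. Choose $v$ in the relative interior of $w$, and let $\lambda_x^w$ be the component of $v$ orthogonal to $x$. Then A1–A3 hold. The labels along a path are orthonormal, so the intervals in a slice of dimension $j$ have length at most $j$.

Intervals of length one are trivial. On an interval of length two, $\mathcal I_x$ has rank one and $Q_x(1,1)=\sin\vartheta/(\alpha_1\alpha_2)$, where $\vartheta$ is the angle between the two labels at $x$. So H1–H3 hold there.

On an interval of length three, the labels $\alpha_i$ at $x$ span the cone over a convex polygon. The module $\partial\mathcal I_x$ consists of the tuples $(f_i \bmod\alpha_i)$ with $f_i\equiv f_{i+1}$ modulo $(\alpha_i,\alpha_{i+1})$. H1 asks for a tuple that vanishes wherever $\alpha_j(\eta)<0$, and whose $i$-th entry is the product of those of $\alpha_{i\pm1}$ that are negative at $\eta$. There are three cases.

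- If both are negative, take a tuple supported at $i$.
- If only $\alpha_{i-1}$ is negative, take $f_i=\alpha_{i-1}$, take $f_{i+1}$ to be the matching multiple of $\alpha_{i+2}$, and let the other entries be zero. The case of $\alpha_{i+1}$ is symmetric.
- If neither is negative, then by convexity no $\alpha_j$ is, and we take the constant tuple.

So Theorem 2.1 applies.

The same labeling of the cone over a regular pentagram satisfies A1–A3, and its planar slices satisfy the Hodge package. But a generic linear function has two local minima on a pentagram, while the only tuples of degree zero are the constants. So H1 fails, and slices of dimension three cannot be omitted from the theorem.

## Appendix

A *duality module* of degree $n$ is a finite-dimensional graded $\mathbb R[u]$-module $L$ with a nondegenerate symmetric form $\langle\,,\rangle$ that pairs $L_k$ with $L_{n-k}$, and for which $u$ is self-adjoint. For $2k\le n$ put $(a,b)=\langle u^{n-2k}a,b\rangle$ on $L_k$. Then $u:L_{k-1}\to L_k$ preserves $(\,,)$. The *primitive part* $\Pi_k$ is the orthogonal of $uL_{k-1}$, which is the kernel of $u^{n-2k+1}$.

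The *Hodge–Riemann relations* in degree $k$ say that $(-1)^k(\,,)$ is positive definite on $\Pi_k$. If they hold in all degrees up to $k$, then $(\,,)$ is nondegenerate on $L_k$, which is *hard Lefschetz*, and $L_k=\bigoplus_ju^j\Pi_{k-j}$. If they hold for all $k\le n/2$, we call $L$ a *Lefschetz module*.

Let $L^0\to L^1\to\cdots$ be a bounded complex of $\mathbb R[u]$-modules in which $L^i$ is a duality module of degree $n-i$. Assume that the differential $D$ has degree zero and that $DD^*+D^*D=u$.

**Lemma A.1.** *If $L^{i-1}$, $L^i$ and $L^{i+1}$ are Lefschetz modules, then the complex is exact at $L^i_k$ for $i+2k<n$.*

*Proof.* Let $a\in L^i_k$ be a cocycle, and write $a=p+ua'$ with $p$ primitive. The form on $\Pi_k^i$ is definite, so after subtracting a coboundary we may assume that $p$ is orthogonal to $D\Pi_k^{i-1}$. The operator $u^{n-i-2k+1}$ kills $p$, and hence kills $Dp$ and $D^*p$. Therefore
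$$Dp\in\Pi^{i+1}_k\oplus u\Pi^{i+1}_{k-1},\qquad D^*p\in\Pi^{i-1}_{k+1}\oplus u\Pi^{i-1}_k.$$
Since $Dp=-uDa'$, the first element lies in $u\Pi^{i+1}_{k-1}$. Since $(D^*p,ub)=(p,Db)=0$ for $b\in\Pi^{i-1}_k$, the second lies in $\Pi^{i-1}_{k+1}$. Now
$$(p,p)=(Dp,Dp)+(D^*p,D^*p).$$
After multiplication by $(-1)^k$, the right side is nonpositive, and the left side is positive unless $p=0$. So $p=0$. Then $uDa'=0$, and $Da'=0$ by hard Lefschetz. We conclude by induction on $k$. ∎

**Lemma A.2.** *Suppose $L^i$ is a Lefschetz module for every $i\ge1$, and the complex is exact at $L^i_k$ whenever $i+2k<n$. Then $L^0$ satisfies the Hodge–Riemann relations in degrees less than $n/2$.*

*Proof.* For $i\ge1$ and $i+2k\le n$, put $Z_k^i=DL_k^{i-1}$. We claim that $(-1)^k(a,a)>0$ for every nonzero $a\in Z_k^i$ orthogonal to $uZ^i_{k-1}$. We argue by induction on $k$, for all $i$ at once. In particular we may assume that the form is nondegenerate on $Z_{k-1}^{i+1}$.

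The functional $c\mapsto(a,uc)$ on $L^i_{k-1}$ vanishes on $Z^i_{k-1}=\ker D$. So there is $b\in Z_{k-1}^{i+1}$ with
$$(a,uc)=(b,Dc)=(D^*b,uc)\qquad\text{for all }c\in L^i_{k-1}.$$
Thus $p=a-D^*b$ is primitive. Since $Da=0$ and $Db=0$, we have $(a,D^*b)=0$ and $(D^*b,D^*b)=(b,b)$. Hence
$$(a,a)=(p,p)-(b,b).$$
For $c\in L^i_{k-2}$ we have
$$(b,uDc)=(a,u^2c)=(a,uDD^*c)+(a,uD^*Dc)=0.$$
The first term vanishes by the assumption on $a$, and the second because $Da=0$. So $b$ is orthogonal to $uZ_{k-2}^{i+1}$, and by induction $(-1)^{k-1}(b,b)>0$ unless $b=0$. The elements $p$ and $b$ are not both zero, so the claim follows.

For $2k<n$, the map $D:L_k^0\to Z_k^1$ is bijective and commutes with $u$. It is an isometry, because $D^*D=u$ on $L^0$. So the claim for $i=1$ is the lemma. ∎
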